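\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}

\title{An instanton inequality for non-orientable slice surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mainagain}{Theorem \ref{thm:main}}
\newtheorem*{bridgeagain}{Theorem \ref{thm:bridge}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\RP}{\mathbb{RP}^2}

\begin{document}

\begin{abstract}
Each unoriented slice-torus invariant gives a lower bound for the non-orientable 4-genus $\gamma_4$, but all of these bounds vanish on alternating knots. We prove an inequality of a different kind: the normal Euler number of a surface in $B^4$ is at most a constant times its first Betti number, where the constant is determined by the $SU(2)$-representations and the Alexander polynomial of the boundary knot. The proof uses singular instantons whose holonomy around a non-orientable surface is allowed to vary.
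It follows that $\gamma_4(nK)$ grows linearly in $n$ whenever the signature, or some unoriented slice-torus invariant, of $K$ is non-zero. We also show that $\gamma_4$ is unbounded on two-bridge knots, and that it equals $n$ for the connected sum of $3n$ right-handed trefoils.
\end{abstract}

\maketitle

\section{Introduction}

Surfaces in this paper are smooth, compact, connected and properly embedded. The {\it non-orientable 4-genus} $\gamma_4(K)$ of a knot $K$ is the least first Betti number of a non-orientable surface in $B^4$ bounded by $K$. Batson \cite{Bat} proved that it is unbounded. Since then, concordance homomorphisms $f$ with
\begin{equation}\label{eq:slice}
\left|f(K)-\frac{e(F)}{4}\right|\le\frac{b_1(F)}{2}
\qquad\text{for all surfaces $F\subset B^4$ with $\partial F=K$}
\end{equation}
have been found in knot Floer homology \cite{OSS}, Khovanov homology \cite{Bal} and instanton homology \cite{DS2,KM5}. Here $e(F)$ is the normal Euler number. Half of the signature, $\sigma/2$, also satisfies \eqref{eq:slice} by Gordon and Litherland \cite{GoL}, and so $|f-\sigma/2|\le\gamma_4$. Sato \cite{Sato} gave a geometric meaning to the common value of three of these homomorphisms on torus knots. He calls a homomorphism with these values and with property \eqref{eq:slice} an {\it unoriented slice-torus invariant}.

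No such bound can see an alternating knot, because its two checkerboard surfaces are definite and force $f=\sigma/2$. The other Floer-theoretic bounds \cite{BKST,GM} are also bounded on alternating knots, and the classical obstructions in \cite{GiL} give at most $\gamma_4\ge3$. As far as we know, it was open whether $\gamma_4$ is bounded on two-bridge knots, or on connected sums of trefoils. We answer both questions by proving an inequality in which $e(F)$ appears with a different slope.

\begin{dfn}\label{dfn:alpha}
Let $0<\alpha<1/2$. A knot $K$ is {\it $\alpha$-abelian} if $\Delta_K(e^{4\pi i\alpha})\neq0$ and every representation $\pi_1(S^3\setminus K)\to SU(2)$ that sends a meridian to a matrix with eigenvalues $e^{\pm2\pi i\alpha}$ has abelian image. We set
\[
\alpha_0(K):=\sup\{a\le 1/2\mid K\text{ is $\alpha$-abelian for all }0<\alpha<a\}.
\]
\end{dfn}

This number is always positive (Lemma~\ref{lem:alpha}), and it is $1/2$ for the unknot $U$.

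\begin{thm}\label{thm:main}
Let $K=J\#T_{p_1,q_1}\#\cdots\#T_{p_n,q_n}$, where $J$ is any knot, $n\ge0$, and the $T_{p_j,q_j}$ are non-trivial positive torus knots. If $F\subset B^4$ is a non-orientable surface with boundary $K$ and $0<\alpha<\alpha_0(J)$, then
\begin{equation}\label{eq:main}
\alpha\, b_1(F)+\alpha^2 e(F)+\sum_{j=1}^n\frac{(2\alpha p_jq_j-1)^2}{4p_jq_j}\ \ge\ 0 .
\end{equation}
In particular, every surface $F\subset B^4$ bounded by a knot $K$ satisfies
\begin{equation}\label{eq:slope}
\alpha_0(K)\,|e(F)|\le b_1(F).
\end{equation}
\end{thm}

Inequality \eqref{eq:slice} says that $e(F)$ is close to $4f(K)$, while \eqref{eq:slope} says that it is close to $0$. The two conflict for the $n$-fold connected sum $nK$, because $\alpha_0$ does not decrease when $K$ is replaced by $nK$. Write $c(K)$ for the crossing number, and $\gamma_4^{\mathrm{st}}(K)=\lim\gamma_4(nK)/n$ for the stable non-orientable 4-genus of Golla and Marengon \cite{GM}.

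\begin{thm}\label{thm:linear}
Let $f$ be $\sigma/2$ or any unoriented slice-torus invariant. For every non-trivial knot $K$ and every $n\ge1$,
\[
\gamma_4(nK)\ge\frac{2|f(K)|}{1+\pi c(K)}\,n .
\]
In particular, every knot with non-zero signature has $\gamma_4^{\mathrm{st}}(K)>0$.
\end{thm}

The full inequality \eqref{eq:main} is sharp enough to give exact values.

\begin{thm}\label{thm:sums}
Let $q_1,\dots,q_n\ge3$ be odd and $h=\gamma_4(T_{2,q_1}\#\cdots\#T_{2,q_n})$. Then
\[
(n-h)^2\le(n+h)\sum_{j=1}^n\frac1{q_j}.
\]
Moreover:
\begin{enumerate}
\item if $\sum 1/q_j<1/(2n-1)$, then $h=n$;
\item $\gamma_4(nT_{2,3})=\lceil n/3\rceil$ whenever $n\not\equiv2\pmod3$, and $\gamma_4^{\mathrm{st}}(T_{2,3})=1/3$.
\end{enumerate}
\end{thm}

Thus $\gamma_4^{\mathrm{st}}$ need not be an integer. Our last application concerns prime knots.

\begin{thm}\label{thm:bridge}
The non-orientable 4-genus is unbounded on two-bridge knots. For every $\varepsilon>0$, infinitely many two-bridge knots satisfy $\gamma_4(K)\ge c(K)^{1-\varepsilon}$.
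\end{thm}

Our proof of Theorem~\ref{thm:main} follows the strategy by which Kronheimer and Mrowka proved the adjunction inequality for oriented surfaces \cite{KM1,KM2}. A count of singular instantons is non-zero when the holonomy parameter $\alpha$ is small, and it does not depend on $\alpha$. Hence the energy, which here is the left-hand side of \eqref{eq:main}, can never be negative. The terms for torus knots come from the orbifold line bundles of Fintushel and Stern \cite{FS}.

Non-orientable surfaces have been used in singular instanton theory before, at $\alpha=1/4$ \cite{DS2,KM4,KM5}. To let $\alpha$ vary, we twist the singularity by the orientation bundle of the surface. There are then no reducible connections, and so no wall-crossing. The main work is to define a count in this setting and to show that it is odd. We note that \eqref{eq:main} does not improve the known bounds on $\gamma_4$ of a single torus knot.

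\section{Preliminaries}

\subsection{Elementary cobordisms}
We use three kinds of cobordisms of pairs $(W,C)$ between knots in $S^3$, which we call {\it elementary}. Normal Euler numbers are taken relative to the Seifert framings.
\begin{enumerate}
\item[(A)] $C$ is an annulus, and $W$ is $S^3\times[0,1]$ or $(S^3\times[0,1])\#\CPb$.
\item[(B)] $C\subset S^3\times[0,1]$ is the trace of an $H(2)$-move, that is, a band move from a knot to a knot. It is a twice-punctured $\RP$.
\item[(T)] Take the $(p,q)$-weighted blow-up of $B^4\subset\C^2$ at the origin. It is a negative definite orbifold with two isolated singular points, of orders $p$ and $q$. The proper transform of the cone on $T_{p,q}$ is a smooth disk which misses these points and has $e=-pq$. Its boundary sum with a product gives an annulus $C$ from any knot $J$ to $J\#T_{p,q}$.
\end{enumerate}
Let $C_+$ be the cobordism of type (B) from $U$ to $U$ given by a standard half-twisted band, with the twist chosen so that $e(C_+)=2$. It is obtained by puncturing an unknotted $\RP\subset S^4$ twice.

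The following normal form is well known; see \cite{Kam}.

\begin{lem}\label{lem:normal}
A non-orientable cobordism $C\subset S^3\times[0,1]$ between knots is the composite of a concordance, $h=-\chi(C)$ cobordisms of type {\rm(B)}, and a concordance.
\end{lem}
\begin{proof}
Put the minima first and the maxima last. Since $C$ is connected, some of the saddles form a concordance with the minima, and some of the others form a concordance with the maxima. What remains is a non-orientable surface made by attaching $h$ bands to a knot, and ending in a knot. By the classification of surfaces, band slides turn these into $h$ orientation-reversing bands with unlinked pairs of feet. Attach them one at a time.
\end{proof}

\subsection{Singular instantons along non-orientable surfaces}\label{subsec:gauge}
Let $(W,C)$ be a composite of elementary cobordisms from $K_0$ to $K_1$. Let $\mathfrak o$ be the orientation bundle of $C$, which is also that of its normal bundle. {\it Bundle data} $(E,s)$ consist of
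\begin{itemize}
\item an orbifold $U(2)$-bundle $E\to W$, trivialized near $\partial W$, with a fixed connection on $\det E$, and
\item a section $s$ of $\su(E)|_C\otimes\mathfrak o$ with eigenvalues $\pm i$, constant near $\partial C$.
\end{itemize}
An angular form $\eta$ of the normal bundle takes values in $\mathfrak o$, so $s\otimes\eta$ is an ordinary $\su(E)$-valued form. We consider connections on the complement of $C$ which are modelled near $C$ on $A^0+\alpha\,s\otimes\eta$, where $A^0$ is smooth and preserves $s$. Their meridional holonomy has eigenvalues $e^{\pm2\pi i\alpha}$. Each of them induces a connection on $E|_C$ preserving $s$.

Put $k=-\frac14p_1(\su(E))$, and let $d$ be minus the twisted Euler number of the plane bundle $s^\perp\to C$, both relative to the boundary. For oriented $C$, the numbers $k$ and $d/2$ are the instanton and monopole numbers of \cite{KM1}. If $W$ is smooth and $\det E$ is trivial, then bundle data are classified by $(k,d)\in\Z^2$ with $d\equiv\chi(C)\pmod 2$. In general, the determinant and the isotropy representations fix $k$ modulo $\Z$.

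Fix a compact interval $I\subset(0,1/2)$. Give $W$ cylindrical ends and a metric with cone angle $2\pi/\nu$ along $C$, where $\nu$ is a multiple of $4$ and is large enough for the analysis of \cite{KM1} to hold for all $\alpha\in I$. We always assume that
\begin{equation}\label{eq:range}
\alpha\in I\quad\text{and}\quad\alpha<\min\{\alpha_0(K_0),\alpha_0(K_1)\}.
\end{equation}
Then each end carries just one flat connection $\theta$. It is abelian, it has stabilizer $U(1)$, and it is non-degenerate by the condition on the Alexander polynomial (see \cite{Im}). We consider anti-self-dual connections asymptotic to $\theta$, modulo gauge transformations of determinant one. Their energy $\kappa$ is given by
\begin{equation}\label{eq:energy}
\kappa=k+\alpha d-\alpha^2e(C).
\end{equation}
The expected dimension of their moduli space is $\iota-1$, where
\begin{equation}\label{eq:index}
\iota=\ind(E)+3+2d+\chi(C).
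\end{equation}
Here $\ind(E)$ is the index of the usual anti-self-duality operator on $W$ capped off by two balls. It equals $8k-3$, plus a term depending only on the isotropy representations. The numbers $k,d,\kappa,\iota$ are additive under composition.

For closed oriented surfaces, the energy and index formulas are those of \cite{KM1}. They come from the Chern--Weil formula and the orbifold index theorem. In both, the contribution of the surface is the integral of a local density that is unchanged when the local orientation and $s$ are reversed together. So they hold for closed non-orientable surfaces as well (compare \cite[Section 2]{KM4}). To obtain \eqref{eq:index}, cap off each end by a pushed-in Seifert surface with its flat abelian connection. A cap of genus $g$ has index $-1-2g$, up to a term given by the Levine--Tristram signature at $e^{4\pi i\alpha}$ \cite{Im}. This signature vanishes by \eqref{eq:range}.

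We use the following standard analytic results. The references state them for orientable $C$. The estimates in their proofs are local near $C$, where an orientation can be chosen, so they apply to the connections above.

\smallskip
\noindent{\bf Transversality} (\cite[Section 3]{KM3}, \cite{DS2,Im}). There are arbitrarily small holonomy perturbations for which $\theta$ remains the only critical point, and all irreducible solutions on $W$ and on the cylinders are regular, for all bundle data. The same holds in the parametrized sense along generic paths of metrics, perturbations and parameters $\alpha$. A reducible solution with $\iota=0$ persists and can be made regular. Solutions have $\kappa\ge-\epsilon$, where $\epsilon\to0$ with the size of the perturbation.

\smallskip
\noindent{\bf Compactness} (\cite[Sections 7 and 8]{KM1}, \cite{KM3}, and \cite{FS,Fur} for isolated singular points). A sequence of solutions with fixed bundle data has a subsequence which converges, away from finitely many bubble points, to a solution together with finitely many non-constant trajectories on the ends and on any stretched necks. Each bubble carries $k\ge0$. A bubble on $C$ carries $\iota\ge4$, a bubble at another smooth point carries $\iota\ge8$, and a bubble at an isolated singular point carries $\iota\ge2$.

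\smallskip
\noindent{\bf Gluing} (\cite[Chapter 4]{Don}, \cite{DS1}). For long necks, the solutions near a chain of regular solutions are parametrized by that chain and one element of $U(1)$ for each neck, modulo the stabilizers of the members of the chain.

\smallskip
We add two observations.

\begin{lem}\label{lem:basic}
If $C$ is non-orientable, then every connection as above is irreducible. A non-constant trajectory on a cylinder has $\iota\ge4$, also in a generic one-parameter family.
\end{lem}
\begin{proof}
A non-zero parallel section of $\su(E)$ commutes with the meridional holonomy. Along $C$ it is therefore a multiple of $s$, and it trivializes $\mathfrak o$.

A non-constant trajectory is irreducible, since $H^2(S^3)=0$. In a one-parameter family, its moduli space modulo translation has dimension $\iota-1$, so $\iota\ge1$. On a cylinder, $\iota=8k+2d$ is divisible by $4$.
\end{proof}

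\subsection{Basic bundle data}\label{subsec:basic}
We give each elementary cobordism the following {\it basic} bundle data.
\[
\begin{array}{c|cccc}
 & k & d & \iota & \kappa\\ \hline
\text{(A)} & 0 & 0 & 0 & -\alpha^2e(C)\\
\text{(B)} & 0 & 1 & 1 & \alpha-\alpha^2e(C)\\
\text{(T)} & 1/(4pq) & -1 & 0 & (2\alpha pq-1)^2/(4pq)
\end{array}
\]
In cases (A) and (B), $E$ is trivial. In case (T), the orbifold line bundles are the powers of one bundle $N$, which has $c_1(N)^2=-1/(pq)$ and degree $\pm1$ on $C$. We take $E=N\oplus\C$ and a diagonal $s$, with the sign for which $d=-1$. The number $\ind(E)$ is the Fintushel--Stern invariant $R(p,q)$ \cite{FS}. By Neumann and Zagier \cite{NZ} it equals $2b-3$, where $b$ is the integer of the form $\frac1{pq}+\frac{\beta_1}p+\frac{\beta_2}q$ with $0<\beta_1<p$ and $0<\beta_2<q$. So $b=1$, and \eqref{eq:index} gives $\iota=0$.

In cases (A) and (T) we have $b_1(W)=b^+(W)=0$, so each splitting of a bundle carries exactly one reducible solution. We list those with the basic determinant and arbitrary isotropy. In case (A) they have $k=m^2$ with $m\in\Z$, and only $m=0$ occurs if there is no blow-up. In case (T) their adjoint line bundles are $N^m$ with $m$ odd, and they have $k=m^2/(4pq)$ and $d=-m$. In both cases $d$ is linear in $m$. This gives:

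\begin{lem}\label{lem:reducible}
On a cobordism of type {\rm(A)} or {\rm(T)}, the number $\iota$ is bounded below on these reducible solutions. If such a solution has $k$ at most the basic value, then either it is the unique reducible with the basic data, or it has $\iota=4$.
\end{lem}

The second possibility is $m=-1$ in case (T).

\section{Proof of Theorem \ref{thm:main}}

We recall the statement.

\begin{mainagain}
If $F$ is a non-orientable surface bounded by $J\#T_{p_1,q_1}\#\cdots\#T_{p_n,q_n}$, then \eqref{eq:main} holds for $0<\alpha<\alpha_0(J)$. In particular, \eqref{eq:slope} holds for all knots and surfaces.
\end{mainagain}

Let $(W,C)$ be a composite of elementary cobordisms in which $h\ge1$ are of type (B), and suppose that these, $B_1,\dots,B_h$, are consecutive. Let $M(C)$ be the moduli space for the composite of the basic data. It contains no reducibles and has dimension $h-1$.

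For $1\le j<h$, choose a loop $\lambda_j\subset B_j\cup B_{j+1}$ which starts on the common boundary, runs around a one-sided loop in $B_j$, and then runs around a one-sided loop in $B_{j+1}$. We arrange that no point lies on more than two of these loops. Since $\lambda_j$ preserves orientation, the holonomy of $E|_C$ around it commutes with $s$. After orienting $C$ at the base point, we may regard this holonomy as an element of $U(1)\subset SU(2)$. We obtain a map
\[
H\colon M(C)\to U(1)^{h-1}.
\]
For a generic $z\in U(1)^{h-1}$, we define
\[
N_\alpha(C):=\#H^{-1}(z)\in\Z/2 .
\]
When $h=1$, this is just the number of points of $M(C)$.

\begin{lem}\label{lem:invariance}
The set $H^{-1}(z)$ is finite. Its parity does not depend on $z$, the metric, the small perturbation, or the parameter $\alpha$ in the range \eqref{eq:range}.
\end{lem}
\begin{proof}
Join two choices by a generic path. By Sard's theorem, we may assume that every subset of the $h-1$ holonomy conditions is cut out transversely in every moduli space. The parametrized space $\bigcup H^{-1}(z)$ is a 1-manifold, and we claim that it is compact.

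Suppose that a limit has $u$ bubbles on $C$, has $v$ other bubbles, and has $t$ non-constant trajectories. By Lemma~\ref{lem:basic}, its component $A$ on $W$ is irreducible, and $\iota$ has dropped by at least $4u+2v+4t$. The holonomy condition still holds on every loop that misses the bubbles, so at most $2u$ conditions are lost. Hence $A$ lies in a regular parametrized space of dimension at most $1-2u-2v-4t$. This forces $u=v=t=0$. The same count without a parameter proves finiteness.
\end{proof}

\begin{lem}\label{lem:product}
There is $\alpha_1>0$, depending only on the elementary pieces of $C$ and not on $I$ or $\nu$, such that
\[
N_\alpha(C)=\prod_{j=1}^hN_\alpha(B_j)\qquad\text{for all $\alpha\in I$ with $\alpha\le\alpha_1$.}
\]
\end{lem}
\begin{proof}
Let $C_1,\dots,C_r$ be the pieces, with basic values $k_j,\iota_j,\kappa_j$. Take $\alpha_1$ smaller than $\alpha_0$ of every knot in their boundaries. Stretch all the necks, and consider a limit of elements of $M(C)$. Let $A_j$ be its component on $C_j$.

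Together with the bubbles on $C_j$, the connection $A_j$ carries $k=k_j+a_j$ and $\iota=\iota_j+b_j$ for some integers $a_j,b_j$. By \eqref{eq:energy} and \eqref{eq:index}, it then carries the energy
\begin{equation}\label{eq:piece}
\kappa_j+(1-4\alpha)a_j+\tfrac12\alpha b_j\ge-\epsilon .
\end{equation}
Each trajectory, together with its bubbles, has integers $a$ and $b\ge4$ satisfying the same relation with $\kappa_j$ replaced by $0$. Here we include constant trajectories that carry bubbles. The sum of all the $a$'s is zero, and so is the sum of all the $b$'s.

An irreducible $A_j$ has $\iota\ge1$. By Lemma~\ref{lem:reducible}, all the $b_j$ are therefore bounded below by a constant depending only on the pieces. Hence all the $b$'s are bounded above by such a constant. As $\alpha\to0$, we have $\kappa_j\to k_j\le1/24$. For small $\alpha_1$, inequality \eqref{eq:piece} thus shows that every $a$ is non-negative. So every $a$ is zero.

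Bubbles have $k\ge0$, so $k(A_j)\le k_j$. Lemma~\ref{lem:reducible} now gives $\iota(A_j)\ge\iota_j$ for every $j$. In cases (A) and (T), equality holds only for the basic reducible. The total is $\sum\iota_j$, so equality holds for all $j$, and there are no bubbles or trajectories. The limit therefore consists of one point of each $M(B_j)$ and the basic reducible on each of the other pieces.

These solutions are regular, so the gluing theorem describes all of $M(C)$ when the necks are long. The stabilizer of each reducible absorbs one gluing parameter. Thus $M(C)$ is a disjoint union of tori $(U(1)/\pm1)^{h-1}$, one for each point of $\prod M(B_j)$. The $j$-th coordinate $g_j$ is the gluing parameter between $B_j$ and $B_{j+1}$.

Transport around a one-sided loop reverses $s$. So on such a torus, the holonomy around $\lambda_j$ converges uniformly, as the necks grow, to
\[
x_j\,g_j\,y_j\,g_j^{-1}=x_j\,g_j^2\,y_j,
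\]
where $x_j$ and $y_j$ are fixed elements of the non-identity component of the normalizer of $U(1)$ in $SU(2)$. The map $g\mapsto g^2$ from $U(1)/\pm1$ to $U(1)$ is a diffeomorphism. Hence $H$ has odd degree on each torus.
\end{proof}

We next compute one example, using the flip symmetry of \cite[Section 2]{KM1}.

\begin{lem}\label{lem:crosscap}
If $1/4\in I$, then $N_\alpha(C_+)=1$ for all $\alpha\in I$.
\end{lem}
\begin{proof}
Since $\alpha_0(U)=1/2$, Lemma~\ref{lem:invariance} lets us take $\alpha=1/4$. Then $\kappa=1/8$. Bubbles and trajectories have energy at least $1/2$, so the unperturbed moduli space $M$ is compact.

Let $\xi$ be the non-trivial real line bundle on $W\setminus C_+$. It has holonomy $-1$ around the meridian. The flip $A\mapsto A\otimes\xi$ preserves $\alpha=1/4$ and $\kappa$. It replaces $s$ by $-s$ and $d$ by $e(C_+)-d=2-d$. Among the bundle data with $\kappa=1/8$, it therefore preserves the basic data and no others. In particular, it is an involution of $M$.

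We claim that it has exactly one fixed point. An isomorphism $A\cong A\otimes\xi$ is a parallel section of $\operatorname{End}(E)\otimes\xi$. Its trace vanishes because $\xi$ is non-trivial. So $A$ is fixed if and only if there is a parallel splitting $\su(E)=\xi\oplus P$. The double cover branched along $C_+$ is
\[
\widetilde W=(S^3\times[0,1])\#\CPb,
\]
and its covering involution acts on $H^2$ by $-1$. The plane bundle $P$ pulls back to a complex line bundle $L\to\widetilde W$ with an anti-self-dual connection and an antilinear lift of the involution. The condition $\kappa=1/8$ means that $c_1(L)^2=-1$.

This determines $L$ up to complex conjugation, which does not change $P$. By Hodge theory, $L$ has a unique anti-self-dual connection. A parallel antilinear lift exists and is unique up to a constant phase. All such lifts are conjugate, and they are involutions because the branch locus is non-empty. So there is exactly one such connection $\xi\oplus P$.

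The complement of $C_+$ is homotopy equivalent to the dual projective plane, whose preimage in $\CPb$ is a conic. The bundle $L$ has degree $\pm2$ on the conic, so $P$ has twisted Euler number $\pm1$ on the projective plane. Hence
\[
w_2(\xi\oplus P)=w_2(P)+w_1(\xi)^2=0,
\]
and $\xi\oplus P$ lifts to $SU(2)$. The meridional holonomy of a lift defines the section $s$. The two lifts differ by $\xi$, so they are isomorphic. Their bundle data are preserved by the flip and hence are basic. This proves the claim.

At the fixed point, the involution acts on the deformation complex by $+1$ on the $\xi$ summand and by $-1$ on the $P$ summand. The cohomology of the $\xi$ summand is the anti-invariant part of $H^0\oplus H^1\oplus H^+$ of $\widetilde W$, which is zero. So the involution acts by $-1$ on the kernel and the cokernel of the linearized equation, and these have the same dimension. Adding a small linear isomorphism between them makes the fixed point regular, equivariantly. Elsewhere on the compact space $M$ the action is free, so we can achieve equivariant transversality. The perturbed solutions then consist of one fixed point and some free orbits. Their number is odd, and its parity is $N_{1/4}(C_+)$.
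\end{proof}

\begin{prop}\label{prop:band}
Let $B$ be of type {\rm(B)}. There is $\alpha_1>0$, depending only on $B$, such that $N_\alpha(B)=1$ whenever $\alpha\le\alpha_1$ and $I$ contains $\alpha$ and $1/4$.
\end{prop}
\begin{proof}
Let $B$ be given by a band $b$ on a knot $K$, and let $c$ be an unknot disjoint from $K\cup b$. Attaching a $(-1)$-framed 2-handle along $c$ changes $K\cup b$ by a full twist. Let $B'$ be the cobordism given by the twisted band. The band can be attached either before or after the handle. So the resulting cobordism $C\subset(S^3\times[0,1])\#\CPb$ is both $B$ followed by an annulus and an annulus followed by $B'$. In either description the basic data have $(k,d)=(0,1)$. For small $\alpha$, Lemma~\ref{lem:product} gives
\[
N_\alpha(B)=N_\alpha(C)=N_\alpha(B').
\]

By finitely many such twists and their inverses, we can change any crossings of the theta-graph $K\cup b$, and we can add full twists to $b$. We can thus make the graph planar and leave one half twist, of either sign, in $b$. So $N_\alpha(B)=N_\alpha(C_+)$ for small $\alpha$, and Lemma~\ref{lem:crosscap} applies.
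\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Remove a small ball centred on $F$ and turn the result upside down. This gives a cobordism from $K$ to $U$ with normal Euler number $-e(F)$. By Lemma~\ref{lem:normal}, it consists of two annuli and $h=b_1(F)$ consecutive pieces of type (B). Precede it by the $n$ cobordisms of type (T) which lead from $J$ to $K$, and call the composite $C$. By the table in Section~\ref{subsec:basic}, the energy $\kappa$ of its basic data is the left-hand side of \eqref{eq:main}.

Given $\alpha<\alpha_0(J)$, choose $\alpha_1\le\min\{\alpha,1/4\}$ so small that Lemma~\ref{lem:product} applies to $C$ and Proposition~\ref{prop:band} applies to each of its bands. Then take $I=[\alpha_1,\max\{\alpha,1/4\}]$ and fix $\nu$. We have $N_{\alpha_1}(C)=1$. The ends of $C$ are $J$ and $U$, so Lemma~\ref{lem:invariance} gives $N_\alpha(C)=1$. The intermediate knots play no role in this step, since no necks are stretched. Thus solutions exist at $\alpha$ for arbitrarily small perturbations, and $\kappa\ge0$. This is \eqref{eq:main}.

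Take $n=0$ and let $\alpha\to\alpha_0(K)$, to get $-\alpha_0(K)e(F)\le b_1(F)$. Taking mirror images preserves $\alpha_0$ and negates $e$, which gives \eqref{eq:slope} for non-orientable $F$. An orientable surface has $e(F)=0$.
\end{proof}

\section{Connected sums}

In this section we prove Theorems~\ref{thm:linear} and~\ref{thm:sums}. We first describe $\alpha_0$ in terms of diagrams.

Let $X$ be either the unit sphere in $\R^3$ or the plane $\C$, with the Euclidean distance. For $v\in X$, let $R_v$ be the rotation of $X$ about $v$ through the angle $4\pi\alpha$. An {\it $X$-colouring} of an oriented knot diagram assigns a point of $X$ to each arc, so that passing under an arc coloured $v$ applies $R_v^{\pm1}$, according to the sign of the crossing. By the Wirtinger presentation, spherical colourings are the representations in Definition~\ref{dfn:alpha}. Planar colourings form the kernel of the Alexander matrix at $e^{4\pi i\alpha}$. Hence a knot is $\alpha$-abelian if and only if all of its colourings of both kinds are constant.

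\begin{lem}\label{lem:alpha}
We have $\alpha_0(K\#K')\ge\min\{\alpha_0(K),\alpha_0(K')\}$. If $K$ is non-trivial, then $\alpha_0(K)\ge1/(2\pi c(K))$.
\end{lem}
\begin{proof}
The Alexander polynomial is multiplicative. The group of $K\#K'$ is the amalgam of the two knot groups along a meridian, so a representation which is abelian on both is abelian. This proves the first statement.

Consider a colouring of a diagram with $c$ crossings, and let $D$ be the diameter of the set of colours. Since $|R_v^{\pm1}w-w|\le4\pi\alpha|v-w|$, the colour moves by at most $4\pi\alpha D$ at each undercrossing. Any two arcs are separated by at most $c/2$ undercrossings, so $D\le2\pi\alpha cD$. If $\alpha<1/(2\pi c)$, then $D=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
For a surface $F$ bounded by any knot $K$, \eqref{eq:slice} gives $|e(F)|\ge4|f(K)|-2b_1(F)$. Together with \eqref{eq:slope}, this gives
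\begin{equation}\label{eq:gamma}
\gamma_4(K)\ge\frac{4\alpha_0(K)}{1+2\alpha_0(K)}\,|f(K)|.
\end{equation}
Apply this to $nK$. We have $f(nK)=nf(K)$, and $\alpha_0(nK)\ge1/(2\pi c(K))$ by Lemma~\ref{lem:alpha}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
Each summand bounds a M\"obius band, so $h\le n$. Let $F$ realize $h$, and put $S=\sum1/q_j$. The Gordon--Litherland inequality gives $e(F)\le2h-2\sum(q_j-1)$. Substituting this into \eqref{eq:main} with $J=U$, we get
\[
2(n+h)\alpha^2-(n-h)\alpha+\frac S8\ge0\qquad(0<\alpha<1/2).
\]
If $h<n$, we take $\alpha=\frac{n-h}{4(n+h)}$ and obtain $(n-h)^2\le(n+h)S$. If $h=n$, this inequality is trivial. When $h\le n-1$ it implies $1\le(2n-1)S$, which proves (1).

For trefoils we have $S=n/3$, and the inequality reads $(3h-n)(h-2n)\le0$. So $h\ge n/3$. To prove (2), it now suffices to show that $3T_{2,3}$ bounds a M\"obius band.

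The pretzel knot $P(3,3,0)=P(3,3,-1,0)$ is $T\#T$ for a trefoil $T$. One $H(2)$-move in the last column changes it into $P(3,3,-1)$. This is a two-bridge knot of determinant $3$, and hence a trefoil. The Goeritz matrices of the two knots are
\[
\begin{pmatrix}6&-3\\-3&3\end{pmatrix}\cong\begin{pmatrix}3&0\\0&3\end{pmatrix}
\qquad\text{and}\qquad
\begin{pmatrix}6&-3\\-3&2\end{pmatrix}.
\]
They present the linking forms $\langle1/3\rangle\oplus\langle1/3\rangle$ and $\langle-1/3\rangle$. So $P(3,3,-1)$ is the mirror image $T^*$. Thus one $H(2)$-move changes $3T$ into the slice knot $T^*\#T$, and $3T$ bounds a M\"obius band.
\end{proof}

\begin{remark}
The M\"obius band bounded by $3T_{2,3}$ has $e\in\{-10,-14\}$ by the Gordon--Litherland formula, and \eqref{eq:main} excludes $-14$. For $e=-10$, the left-hand side of \eqref{eq:main} is $(8\alpha-1)^2/8$. So equality holds in Theorem~\ref{thm:main} at $\alpha=1/8$.
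\end{remark}

\section{Proof of Theorem \ref{thm:bridge}}

We look for two-bridge knots whose signature grows much faster than $1/\alpha_0$.

\begin{bridgeagain}
For every $\varepsilon>0$, infinitely many two-bridge knots satisfy $\gamma_4(K)\ge c(K)^{1-\varepsilon}$.
\end{bridgeagain}

\begin{proof}
Let $\Gamma$ be the free group on $x,y$, and map it to the pure braid group on four strands by $x\mapsto\sigma_2^2$ and $y\mapsto\sigma_1^2$. Consider a word
\begin{equation}\label{eq:word}
w=x^{a_1}y^{a_2}\cdots x^{a_{2m-1}}y^{a_{2m}}\qquad(a_j\ne0).
\end{equation}
Close its braid by joining strands $1,2$ and $3,4$ at the top, and strands $2,3$ and $1,4$ at the bottom. The result is a two-bridge knot $K(w)$, which bounds a linear plumbing of twisted annuli. Up to sign, its symmetrized Seifert matrix is tridiagonal, with diagonal entries $2a_j$ and off-diagonal entries $1$. This matrix stays non-singular as the off-diagonal entries are scaled to zero. Hence
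\[
|\sigma(K(w))|=|\phi(w)|,\qquad\text{where }\phi(w)=\sum_j\operatorname{sign}(a_j).
\]

Fix $r\ge2$ with $1/r<\varepsilon$, and let $\Gamma_r$ be the $r$-th term of the lower central series, with $\Gamma_1=\Gamma$. We claim that $\Gamma_r$ contains a word \eqref{eq:word} with $\phi(w)\ne0$. The sum of the signs of the exponents in a reduced word is a quasimorphism on $\Gamma$ \cite{Rol}. Its homogenization $\bar\phi$ agrees with $\phi$ on the words \eqref{eq:word}. If $\bar\phi$ vanished on $\Gamma_r$, it would descend to the nilpotent group $\Gamma/\Gamma_r$, on which every homogeneous quasimorphism is a homomorphism. This is impossible, because $xyxyx^{-2}y^{-2}$ lies in the commutator subgroup and has $\phi=2$. A non-trivial element of $\Gamma_r$ is conjugate to a word \eqref{eq:word}, so the claim follows. Fix such a word $w$.

We now estimate $\alpha_0(K(w^n))$. Orient the strands as in $K(w)$. For either space $X$, a pure braid $g$ takes the colours at the top to those at the bottom by a diffeomorphism $\Phi^g_\alpha$ of $X^4$. This defines an action which depends smoothly on $\alpha$, is trivial at $\alpha=0$, and fixes the constant colourings. Since $w\in\Gamma_r$, the difference $\Phi_\alpha^w-\mathrm{id}$ vanishes to order $r$ at $\alpha=0$. It also vanishes on the diagonal of $X^4$. So there is a constant $M$ with
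\[
|\Phi^w_\alpha(v)_j-v_j|\le M\alpha^r\diam(v)
\qquad(v\in X^4,\ 1\le j\le4,\ 0<\alpha<1/2).
\]
Here we use compactness for the sphere and linearity for the plane.

A colouring of $K(w^n)$ has colours $(u,u,u',u')$ at the top. Put $D=|u-u'|$. Each copy of $w$ multiplies the diameter by at most $1+2M\alpha^r$. Along the whole braid, each colour therefore moves by at most $\frac12\big((1+2M\alpha^r)^n-1\big)D$. The second and third colours agree at the bottom, so
\[
D\le\big((1+2M\alpha^r)^n-1\big)D .
\]
If $2Mn\alpha^r<\log2$, then $D=0$ and the colouring is constant. Hence $\alpha_0(K(w^n))\ge\delta n^{-1/r}$ for some $\delta>0$ independent of $n$.

Finally, apply \eqref{eq:gamma} with $f=\sigma/2$. Since $\alpha_0\le1/2$ and $|\sigma(K(w^n))|=n|\phi(w)|\ge n$, we obtain
\[
\gamma_4(K(w^n))\ge\delta\, n^{1-1/r}.
\]
The crossing number of $K(w^n)$ is at most a constant times $n$, and $1/r<\varepsilon$. So the desired inequality holds for all large $n$.
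\end{proof}

\end{document}
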